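\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage[round]{natbib}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\err}{err}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cube}{\{-1,1\}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}

\title{On the quantum query complexity of learning halfspaces\\ on the Boolean cube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Learning a halfspace on the $n$-dimensional Boolean cube under the uniform distribution takes $\Omega(n)$ classical membership queries.
Exponential quantum savings were recently obtained when queries may leave the cube, and when the target is the unweighted majority of a hidden set of variables.
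We show that neither restriction is needed.
Every Boolean halfspace, with arbitrary weights and threshold, can be properly learned to error $\eps$ from $\poly(\log(n/\eps))/\sqrt{\eps}$ quantum queries on the cube.
This is optimal up to the polylogarithmic factor.
For small constant error the query complexity is $(\log n)^{\Theta(1)}$, whereas $\Omega(\sqrt n/\log n)$ uniform quantum examples are necessary.
\end{abstract}

\section{Introduction}

We ask how many quantum membership queries are needed to learn a halfspace on the Boolean cube, as a function of the \emph{dimension} $n\ge2$ and the \emph{error} $\eps\in(0,1/2)$.

A \emph{halfspace} is a function $f\colon\cube^n\to\cube$ of the form $f(x)=\sign(w\cdot x-\theta)$, with $w\in\R^n$ and $\theta\in\R$.
We always choose the representation so that $w\cdot x\neq\theta$ on the cube.
A \emph{query} applies the unitary $|x,b\rangle\mapsto|x,b\oplus\one\{f(x)=1\}\rangle$.
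For every halfspace $f$, the learner must output, with probability at least $3/4$, a classical description of a function $g$ with
\[
 \err(f,g):=\Pr_x[f(x)\ne g(x)]\le\eps ,
\]
where $x$ is uniform on the cube.
The learner is \emph{proper} if $g$ is itself a halfspace.

Let $Q(n,\eps)$ be the least number of queries that suffices.
Only queries are counted, and the computation between them is unrestricted.
A classical query returns one bit, so a classical learner needs $\Omega(n)$ of them.
We show that the quantum complexity hardly depends on the dimension: for $2^{-n}\le\eps\le\eps_0$, where $\eps_0>0$ is an absolute constant,
\[
 \log n+\frac1{\sqrt\eps}
 \;\lesssim\; Q(n,\eps)\;\le\;
 \frac{\poly(\log(n/\eps))}{\sqrt\eps}.
\]

\subsection{Motivation}

Earlier quantum algorithms for this problem treat \emph{majority juntas}, in which $k$ weights equal one and the other weights and the threshold are zero.
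\citet{belovs} identified the $k$ relevant variables with $O(k^{1/4})$ queries, and \citet{ms} gave an explicit algorithm with $\widetilde O(k^{1/4})$ queries.
The closest work to ours is that of \citet{knw}, who reduced this to the optimal $O(\log k)$.
They also showed that a general halfspace can be learned under the Gaussian distribution with $\Theta(\log(n/\eps))$ queries, provided that it can be queried anywhere in $\R^n$.

These results leave open the case of general halfspaces with Boolean queries.
The algorithm for majority juntas comes from a solution of the dual adversary program that uses the equality of the weights.
The algorithm over $\R^n$ locates the separating hyperplane along a line to high precision and then estimates a gradient.
As \citet{knw} point out, that technique is not available on the cube.
There the smallest possible move is a bit flip, whose effect on $w\cdot x$ is one of the unknowns, and the weights may range over exponentially different magnitudes.

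For arbitrary Boolean halfspaces, the best earlier quantum bound we know of is $\widetilde O(n/\sqrt\eps)$, which follows from the learner of \citet{ssg} for VC classes.
We replace the factor $n$ by a polylogarithm and keep the optimal exponent of $\eps$.

\subsection{Techniques}

\paragraph{Lower bounds.}
The lower bounds (Theorem~\ref{thm:lower}) are short consequences of known results and methods.
We use the optimality of Grover search, the real-domain lower bound of \citet{knw}, a packing argument as in \citet{kmt}, and an entropy argument in the style of \citet{adw}.

\paragraph{Upper bounds.}
The main quantum step learns the \emph{signs} of all weights that matter (Theorem~\ref{thm:signs}).
We put a block of variables in superposition and run a binary search along a path in the other variables.
The label need not be monotone along this path, and the step lengths are unknown.
Nevertheless, the \emph{transcript} of the search, ordered lexicographically, is a monotone function of the block's contribution to $w\cdot x$.
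Single-qubit measurements then reveal, for all variables of the block at once, in which direction each of them moves the transcript.
Coherent binary search followed by gradient estimation \citep{jordan} was used over $\R^n$ by \citet{aggw}, \citet{cclw} and \citet{knw}.
Our version needs no numerical value for the crossing point.

Sign learning lets us compare $w_G\cdot x$ with $w_G\cdot y$ in many disjoint groups $G$ of coordinates simultaneously.
We measure lengths in units of a low quantile of $|w\cdot x-\theta|$.
At this scale $w_G\cdot x$ takes few essentially different values, by the dissociated-set argument of inverse Littlewood--Offord theory \citep{tv}.
Approximately sorting the points of $\cube^G$ therefore yields many approximate linear relations among the weights.
Relations from random groups place $w$ near one of a short list of subspaces of polylogarithmic dimension.
We show that the halfspaces near such a subspace have a small cover.
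Finally we select from the cover by weighted majority \citep{lw}, with counterexamples found by Grover search as in \citet{ssg}.

\subsection{Other related works}

\paragraph{Quantum examples.}
A uniform quantum example is a copy of $2^{-n/2}\sum_x|x,f(x)\rangle$.
In the distribution-free model, quantum examples save at most a constant factor \citep{adw}.
For homogeneous halfspaces under the Gaussian distribution, \citet{knw} showed that $\Theta(n^{1/4}/\sqrt\eps)$ uses of an example-preparation unitary and its inverse are necessary and sufficient.

\paragraph{Comparison queries.}
\citet{klmz} showed that comparisons of margins can greatly reduce the number of labels needed to learn halfspaces.
They assume an additional oracle for comparisons, whereas we simulate many comparisons in parallel from ordinary quantum queries.

\subsection{Notations}

Points of a cube are uniformly distributed unless stated otherwise.
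We write $\|\cdot\|$ for the Euclidean and operator norms, $\dist(u,W)$ for the Euclidean distance to a subspace, and $u_G$ for the restriction of $u$ to the coordinates in $G$.
For a Boolean function $h$, let $\Inf_A(h)$ be the probability that $h$ changes when the variables in $A$ are resampled.
It is nondecreasing in $A$.

Given a parameter $p\in(0,1/4)$, we put $L=\ln(n/p)$.
The letter $C$ denotes a sufficiently large absolute constant, which may differ between occurrences, and $\poly(L)$ denotes a quantity at most $CL^C$.
``With high probability'' means with probability at least $1-\poly(L)e^{-L}$.
Elementary facts about linear forms are proved in Appendix~\ref{app:facts}.

\section{Lower bounds on the query complexity}

\begin{theorem}\label{thm:lower}
There is $\eps_0>0$ such that, for all large $n$ and $2^{-n}\le\eps\le\eps_0$,
\[
 Q(n,\eps)=\Omega(\log n+\eps^{-1/2}).
\]
The same task requires $\Omega(n)$ classical membership queries, and it requires $\Omega(\sqrt n/\log n)$ uniform quantum examples.
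\end{theorem}

\begin{lemma}[\citealp{knw}]\label{lem:knw}
There is $\eps_1>0$ with the following property.
Suppose a quantum algorithm queries $\sign(w\cdot x)$ at points of $\R^n$ and, for every unit vector $w$, outputs with probability at least $2/3$ a hypothesis of error at most $\eps_1$ under the standard Gaussian distribution.
Then it makes $\Omega(\log n)$ queries.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $k=\lfloor\log_2(1/(3\eps))\rfloor\le n$.
Each of the $2^k$ conjunctions that fix the first $k$ variables is a halfspace at distance at least $3\eps$ from the constant $-1$.
A learner therefore decides whether a string of $2^k$ bits has weight zero or one.
This takes $\Omega(2^{k/2})$ queries \citep{bbbv}.

Next, in the setting of Lemma~\ref{lem:knw}, draw a Haar orthogonal matrix $O$ and run the Boolean learner on $x\mapsto\sign(w\cdot Ox)$.
Call a unit vector \emph{regular} if its entries are at most $n^{-1/3}$ in magnitude.
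The vector $u=O^{\mathsf T}w$ is regular with probability $1-o(1)$.
Choose a regular $u'$ whose homogeneous halfspace is within $\eps$ of the learner's output.
By the bivariate Lindeberg theorem, the disagreement probabilities of two regular homogeneous halfspaces on the cube and under the Gaussian differ by $o(1)$, uniformly.
So with probability $3/4-o(1)$, the hypothesis $\sign(Ou'\cdot x)$ has Gaussian error at most $2\eps+o(1)$.
Lemma~\ref{lem:knw} gives the bound $\Omega(\log n)$.

For the last two claims, assume $n$ is odd by ignoring a variable if necessary.
Take $e^{\Omega(n)}$ vectors $a\in\cube^n$ with pairwise Hamming distances in $[n/4,3n/4]$.
By the central limit theorem, the halfspaces $\sign(a\cdot x)$ have pairwise distance $\Omega(1)$.
By Fano's inequality, a learner must acquire $\Omega(n)$ bits of information about a uniformly chosen $a$.
This gives the classical bound.
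Each variable is pivotal with probability $O(n^{-1/2})$, so each input qubit of a quantum example is found in the state $|-\rangle$ with probability $O(n^{-1/2})$.
By subadditivity over qubits, the average over $a$ of $N$ examples has entropy $O(N\sqrt n\log n)$.
Holevo's bound completes the proof.
\end{proof}

\section{Upper bounds on the query complexity}

This section proves our main result.

\begin{theorem}\label{thm:main}
For all $n\ge2$ and $\eps\in(0,1/2)$, there is a quantum algorithm that makes $\poly(\log(n/\eps))/\sqrt\eps$ queries to an arbitrary halfspace $f$ on $\cube^n$ and, with probability at least $3/4$, outputs a halfspace $g$ with $\err(f,g)\le\eps$.
\end{theorem}

We use amplitude amplification and estimation in the following form.

\begin{lemma}[\citealp{bhmt}]\label{lem:grover}
Let $\nu$ be a known distribution on a finite set, and let $E$ be an event decidable with $O(1)$ queries.
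For $\alpha,\delta\in(0,1/2)$, each of the following takes $O(\alpha^{-1/2}\log(1/\delta))$ queries.
\begin{enumerate}
\item[(a)] Output either ``failure'' or a sample from $\nu(\cdot\mid E)$, with failure probability at most $\delta$ if $\nu(E)\ge\alpha$.
\item[(b)] Distinguish $\nu(E)\le\alpha$ from $\nu(E)\ge2\alpha$, with error probability at most $\delta$.
\end{enumerate}
\end{lemma}

\subsection{Signs of the weights}

\begin{theorem}\label{thm:signs}
Let $h(z)=\sign(v\cdot z-t)$ be a halfspace on at most $n$ variables, and let $p\in(0,1/4)$.
With $\poly(L)/\sqrt p$ queries, one can output a set $A$ of \emph{unresolved} variables and a sign for each other variable, such that the following holds with probability at least $1-e^{-L}$.
Every $j\notin A$ has $v_j\ne0$ with the reported sign, and $\Inf_A(h)<p$.
\end{theorem}

The next lemma supplies the parallelism.
For $\sigma,\sigma'\in\{0,1\}^\ell$, let $\operatorname{cmp}(\sigma,\sigma')$ be $1$, $0$ or $-1$ according as $\sigma$ is lexicographically greater than, equal to or less than $\sigma'$.
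Let $\zeta^{j\to\pm}$ denote $\zeta$ with coordinate $j$ set to $\pm1$.

\begin{lemma}\label{lem:parallel}
Let $|T|\le n$, and let $\sigma(\zeta)\in\{0,1\}^\ell$ be the answers received by a deterministic $\ell$-query algorithm on input $\zeta\in\cube^T$.
With $O(\ell^3\xi^{-2}\log(n/\delta))$ quantum queries, one can estimate all the numbers
\[
 D_j=\E_\zeta\operatorname{cmp}\bigl(\sigma(\zeta^{j\to+}),\sigma(\zeta^{j\to-})\bigr),\qquad j\in T,
\]
to within $\xi$, with probability at least $1-\delta$.
\end{lemma}
\begin{proof}
Choose $k\in[\ell]$ uniformly.
By computing and uncomputing, use $O(\ell)$ queries to prepare
\[
 2^{-|T|/2}\sum_\zeta \mathrm i^{\sigma_k(\zeta)}\,|\zeta\rangle\,|\sigma_1(\zeta),\dots,\sigma_{k-1}(\zeta)\rangle ,
\]
where $-1$ and $+1$ are encoded as $|0\rangle$ and $|1\rangle$.
Measure the Pauli observable $Y$ on every qubit of the first register.
For a vector $\psi=a_0|0\rangle+a_1|1\rangle$ we have $\langle\psi|Y|\psi\rangle=2\operatorname{Im}(\overline{a_0}a_1)$.
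So the outcome on qubit $j$ has mean
\[
 \E_\zeta\Bigl[\one\{\sigma_{<k}(\zeta^{j\to+})=\sigma_{<k}(\zeta^{j\to-})\}\,
 \bigl(\sigma_k(\zeta^{j\to+})-\sigma_k(\zeta^{j\to-})\bigr)\Bigr].
\]
These means sum over $k$ to $D_j$.
Thus $\ell$ times the outcome is an unbiased estimate of $D_j$.
Repeat, and apply Hoeffding's inequality and a union bound.
\end{proof}

We apply this to the following \emph{bisection}.
Fix a set $T$ of variables and two points $z,z'$.
On input $\zeta\in\cube^T$, set the variables in $T$ to $\zeta$.
Form a path by switching the other variables from their values in $z$ to their values in $z'$, one at a time in a fixed order.
Query the endpoints, and call $\zeta$ \emph{in range} if their labels are $-1$ and $+1$, in that order.
In this case, bisect until two consecutive points with labels $-1$ and $+1$ are found.
They differ in one variable $k(\zeta)$ and reveal the sign of $v_{k(\zeta)}$.
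Let $\sigma(\zeta)$ list the answers, writing $1$ for the label $+1$ and padding with zeros to a common length $\ell=O(\log n)$.

A \emph{class} is a set of variables of the form $\{j:2^{c-1}<|v_j|\le2^c\}$ with $c\in\mathbb Z$.

\begin{lemma}\label{lem:bisect}
Let $P_j$ be the probability that flipping $\zeta_j$ changes $\sigma(\zeta)$.
\begin{enumerate}
\item[(a)] If $v_j\ne0$ then $D_j=\sign(v_j)P_j$, and otherwise $D_j=0$.
\item[(b)] Let $H$ be a class. If $\zeta$ is in range with $k(\zeta)\in H$ with probability at least $\beta$, then $P_j\ge\beta/6$ for all but at most two $j\in H\cap T$.
\end{enumerate}
\end{lemma}
\begin{proof}
Outside $T$, each query point is determined by the preceding answers.
Given those answers, the next one is a nondecreasing function of $v_T\cdot\zeta$.
Hence $\sigma(\zeta)$ is a lexicographically nondecreasing function of $v_T\cdot\zeta$, which gives (a).

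For (b), let $H$ have index $c$, and suppose $\zeta$ is in range with $k(\zeta)\in H$.
If $\sigma(\zeta')=\sigma(\zeta)$, then the same step of the path crosses the threshold for both inputs, so $|v_T\cdot(\zeta-\zeta')|<2\cdot2^c$.
Among any three variables $j_1,j_2,j_3\in H\cap T$, two have the same sign of $v_j\zeta_j$.
Flipping both changes $v_T\cdot\zeta$ by more than $2\cdot2^c$, and so changes the transcript.
Flipping a fixed pair $j,j'$ changes the transcript with probability at most $P_j+P_{j'}$.
Therefore $\beta\le2(P_{j_1}+P_{j_2}+P_{j_3})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:signs}]
Set $B=\lceil CL\rceil$, $J=2\lceil CL\rceil$, $k_0=\lceil CBL\rceil$ and $\xi=1/(50J)$.
Start with all variables in $A$, and repeat the following round $\lceil Ck_0JL\rceil$ times.
\begin{enumerate}
\item Assign the variables of $A$ independently and uniformly to $B$ blocks.
\item Let $z$ be uniform and let $z'$ be $z$ with $A$ resampled.
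Use Lemma~\ref{lem:grover}(a), with $\alpha=p/2$ and $\delta=1/10$, to sample $(z,z')$ conditioned on $h(z)=-1$ and $h(z')=1$.
End the round if this fails.
\item For each block $T$, run the bisection on one random $\zeta$, and report the sign of $v_{k(\zeta)}$ if $\zeta$ is in range.
Also estimate all $D_j$ to within $\xi$, and report the sign of each estimate of magnitude greater than $\xi$.
\item Remove the reported variables from $A$.
\end{enumerate}
We require all estimates in all rounds to be accurate except with total probability $e^{-L}/2$.
The number of queries is $\poly(L)/\sqrt p$.
When the estimates are accurate, all reported signs are correct by Lemma~\ref{lem:bisect}(a).

Call the $J$ nonempty classes of largest index \emph{relevant}, or all nonempty classes if there are fewer.
Put
\[
 \Psi=\sum_{H\text{ relevant}}\ln(1+|H\cap A|)\le J\ln(n+1).
\]
We claim that a round starting with $\Inf_A(h)\ge p$ decreases $\Psi$ by at least $1/(8k_0)$ with probability at least $1/10$.
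Since $\Psi$ and $\Inf_A(h)$ never increase, the theorem then follows from a Chernoff bound.

Call a relevant class $H$ \emph{large} if $|H\cap A|\ge k_0$.
With probability at least $9/10$, every block contains at least $|H\cap A|/(2B)$ variables of every large class $H$.
Fix such blocks.
The event in step 2 has probability $\Inf_A(h)/2\ge p/2$, so that step succeeds with probability at least $9/10$.
Condition on its success, and consider a uniformly chosen block $T$ and a uniform $\zeta$.

First we bound the probability that $\zeta$ is out of range.
Fix the variables outside $A$.
Let $g$ be the restricted halfspace and $\mu$ the probability of its rarer label.
Restrictions with $\mu<p/100$ contribute at most $p/100$ to the event in step 2, so they have conditional probability at most $1/50$.
Given any other restriction, $z$ and $z'$ are uniform on $g^{-1}(-1)$ and $g^{-1}(1)$.
Resampling $T$ changes the label of each with probability at most $\Inf_T(g)/(2\mu)$.
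By Lemma~\ref{lem:blocks}, the sum of these two probabilities, averaged over $T$, is at most $\sqrt{8\ln(100/p)/B}\le1/50$.

Next we bound the probability that $k(\zeta)$ lies in no relevant class.
Before the conditioning in step 2, every point of the path is uniform.
By Lemma~\ref{lem:lacunary}, the probability that some variable outside the relevant classes changes the label at its step is at most $n2^{-J/2}$.
After conditioning it is at most $2n2^{-J/2}/p\le1/50$.

By Markov's inequality, with probability at least $4/5$ over $(z,z')$, there is a block $T$ for which at least half of all $\zeta$ are in range with $k(\zeta)$ in a relevant class.
There are two cases.

Suppose at least a quarter of all $\zeta$ lead to a relevant class that is not large.
Then with probability at least $1/4$, the single bisection in step 3 removes a variable from such a class.
This decreases $\Psi$ by at least $1/(2k_0)$.

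Otherwise some large class $H$ is reached with probability at least $1/(4J)$.
By Lemma~\ref{lem:bisect}, all but two $j\in H\cap T$ have $|D_j|\ge1/(24J)>2\xi$.
Accurate estimates then remove at least $|H\cap A|/(4B)$ variables of $H$.
This decreases $\Psi$ by at least $1/(8B)$.
Multiplying the probabilities proves the claim.
\end{proof}

\subsection{Small groups of coordinates}

From now on $p$ is fixed.
For each halfspace on $\cube^n$, fix one representation $(w,\theta)$, scaled so that the $p$-quantile of $|w\cdot x-\theta|$ is one:
\begin{equation}\label{eq:norm}
 \Pr[|w\cdot x-\theta|<1]<p\le\Pr[|w\cdot x-\theta|\le1].
\end{equation}
This is possible because $w\cdot x-\theta$ never vanishes.
The resulting weight vectors form a finite set $\mathcal W$ known to the learner.
Let $(w,\theta)$ represent the target $f$.

A \emph{group} is a set of between $s$ and $2s$ coordinates.
We use the parameters
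\[
 s=\lceil CL^2\rceil,\qquad \eta=\frac1{100s},\qquad
 N_0=4sn(4s+1)^{\log_2(1/p)},\qquad K=\lceil\log_2(2N_0/\eta)\rceil .
\]
Since $K=O(L\log s)$, we can choose the constant in $s$ so that $4(K+1)\le s/4$.
Call a vector \emph{small} if it is the sum of a vector of norm at most $\poly(L)$ and a vector with at most $\poly(L)$ nonzero entries.

\begin{lemma}\label{lem:local}
Given any collection of disjoint groups $G$, one can use $\poly(L)/\sqrt p$ queries to output orthogonal projections $P_G$ on $\R^G$, each of rank at most $s/4$, such that with high probability the concatenation of the vectors $(I-P_G)w_G$ is small.
\end{lemma}

The projections come from partitions of $\cube^G$ into cells.
Call $u\in\R^G$ \emph{flat} for a partition if there is a set $\Omega\subseteq\cube^G$ of measure at least $1-\eta$ such that $|u\cdot(x-y)|\le1$ whenever $x,y\in\Omega$ share a cell.
The following lemma is proved in Appendix~\ref{app:flat}.

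\begin{lemma}\label{lem:flat}
For every partition of $\cube^G$ into $2^K$ cells and every $b<\infty$, there is a subspace $W_G$ of dimension at most $4(K+1)$ such that $\dist(u,W_G)\le4s$ for all flat $u$ with $\|u\|\le b$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Set
\[
 \eta_0=\frac{\eta^2}{48K^2},\qquad \rho=\frac{\eta_0^2}{8L},\qquad
 N=\Bigl\lceil\frac{Cs^2}{\rho\eta_0}\Bigr\rceil,\qquad k=\lceil11\ln(8/p)\rceil .
\]

\emph{The algorithm.}
Each group keeps an ordered partition of $\cube^G$ into cells of equal size, starting with a single cell.
There are $K$ phases, each consisting of $N$ independent trials.

In a trial, select each group independently with probability $\rho$.
For each selected group, draw a uniform cell and two independent uniform points $x_G,y_G$ from it.
Define a halfspace $h$ by substituting into $f$ as follows.
Each selected group is controlled by one variable $z_G$, which chooses $x_G$ if $z_G=1$ and $y_G$ if $z_G=-1$.
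All other coordinates remain free variables.
The weight of $z_G$ is $v_G=w_G\cdot(x_G-y_G)/2$.
Run Theorem~\ref{thm:signs} on $h$ with parameter $p/(10k)$.

At the end of the phase, each group chooses $u_G\in\R^G$ such that $u_G\cdot(x_G-y_G)$ has the reported sign whenever a sign was reported for $z_G$.
It takes $u_G=0$ if there is no such vector.
It then splits each cell into a lower and an upper half according to $u_G\cdot x$, breaking ties arbitrarily.
After the last phase, it outputs the projection onto the subspace of Lemma~\ref{lem:flat}, with $b=n\max_{w'\in\mathcal W}\|w'\|$.

The query and rank bounds are immediate.
With high probability all calls to Theorem~\ref{thm:signs} succeed, and then $w_G$ is always a valid choice of $u_G$.

\emph{Most trials are good.}
Let $E=\{x:|w\cdot x-\theta|\le1\}$.
Call a trial \emph{good} if a uniform input of $h$ gives a point of $E$ with probability at least $p/2$.
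This depends only on the selected groups and their pairs.

Let $S$ be the union of the selected groups, and let $\varphi(x_S)=\Pr[E\mid x_S]/\Pr[E]$.
This is the density of the marginal on $S$ of a uniform point of $E$.
Shearer's inequality \citep{cgfs} says that a random subcollection of random variables, containing each with probability $\rho$, has expected entropy at least $\rho$ times the joint entropy.
Since $\Pr[E]\ge p$, it gives $\E[\varphi\ln\varphi]\le\rho\ln(1/p)$, where the expectation is over $S$ and a uniform $x_S$.
By Pinsker's and Jensen's inequalities, $\E|\varphi-1|\le\sqrt{2\rho L}$.

Given $S$, random pairs and a uniform $z$ produce a uniform $x_S$.
In a trial that is not good, the average of $\varphi$ over $z$ is below $1/2$.
So such a trial has probability at most $2\sqrt{2\rho L}=\eta_0$.

Call $G$ \emph{biased} in a phase if $\Pr[\text{not good}\mid G\text{ selected}]>2\eta_0$.
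The standardized selection indicators of the groups are orthonormal.
For a biased group, the inner product of this variable with $\one\{\text{not good}\}$ is at least $\sqrt\rho\,\eta_0$.
By Bessel's inequality, at most $1/(\rho\eta_0)$ groups are biased in each phase.

\emph{Unresolved weights in a good trial.}
Let $A$ be the unresolved set returned by a successful call in a good trial.
We claim that $A$ does not contain $k$ disjoint sets of variables whose weight vectors each have norm at least $2$.

Suppose it does.
By the Paley--Zygmund inequality and symmetry, each set contributes at least $1$ to the linear form with probability at least $3/32$, and at most $-1$ with the same probability.
So contributions of both kinds are present except with probability $2e^{-3k/32}\le p/4$.
If both are present at a point of $E$, then flipping one of the $k$ sets changes the label.
Hence flipping some fixed set changes $h$ with probability at least $p/(4k)$.
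Comparing both points with a common resampling of $A$ shows that this probability is at most $2\Inf_A(h)<p/(5k)$, a contradiction.

It follows that fewer than $k$ unresolved groups have $|v_G|\ge2$.
Packing the other unresolved groups greedily into sets of squared norm in $[4,8)$ shows that they satisfy $\sum v_G^2\le8k$.

Call $G$ \emph{exceptional} if it is biased in some phase, or if it is unresolved with $|v_G|\ge2$ in some good trial.
There are at most $K/(\rho\eta_0)+KNk=\poly(L)$ exceptional groups.
For any other $G$, let $\tau_G$ be the largest $|w_G\cdot(x_G-y_G)|$ over good trials in which $G$ is selected and unresolved, or zero if there are none.
Then
\begin{equation}\label{eq:tau}
 \sum_{G\text{ not exceptional}}\tau_G^2\le32kKN=\poly(L).
\end{equation}

\emph{Each split is nearly correct.}
Fix a phase, condition on the earlier phases, and let $G$ be a group that is not biased in this phase.
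Consider the events
\[
 F_{u,\tau}=\{(x,y):\ w_G\cdot(x-y)>\tau,\ u\cdot(x-y)\le0\},\qquad u\in\R^G,\ \tau\ge0 .
\]
The difference $x-y$ takes at most $3^{2s}$ values, so Sauer's lemma shows that there are $e^{O(s^2)}$ distinct events.
Suppose one has probability greater than $3\eta_0$ under the law of $(x_G,y_G)$.
Then, with probability at least $\rho\eta_0$, a trial is good, selects $G$, and draws a pair in that event.
By the choice of $N$ and a union bound, with high probability every such event is hit by a good trial, for all such groups and all phases.

If $G$ is not exceptional, no good trial of the phase hits $F_{u_G,\tau_G}$.
Indeed, a pair with $w_G\cdot(x-y)>\tau_G$ is resolved, and $u_G$ respects its sign.
Therefore $F_{u_G,\tau_G}$ has probability at most $3\eta_0$.

For a cell $Z$ about to be split, let $m_Z$ be a median of $w_G\cdot x$ on $Z$.
Call $x\in Z$ \emph{misplaced} if it goes to the lower half with $w_G\cdot x>m_Z+\tau_G$, or to the upper half with $w_G\cdot x<m_Z-\tau_G$.
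Suppose a fraction $a_Z$ of $Z$ is misplaced in the first way.
Then at least $a_Z|Z|$ points $y$ of the upper half have $w_G\cdot y\le m_Z$, and all the resulting pairs $(x,y)$ lie in $F_{u_G,\tau_G}$.
So the average of $a_Z^2$ over cells is at most $3\eta_0$.
The second way is symmetric.
Over all phases, the misplaced points thus have measure at most $2K\sqrt{3\eta_0}=\eta/2$.

\emph{The final cells are narrow.}
Discard the misplaced points.
If a remaining point $x$ lies in an earlier final cell than a remaining point $y$, the split that separated them gives
\[
 w_G\cdot x\le w_G\cdot y+2\tau_G .
\]
Call a final cell \emph{wide} if $w_G\cdot x$ varies by more than $2\tau_G+1/n$ over its remaining points.
By the display, the minima of $w_G\cdot x$ over the remaining points of successive wide cells increase by more than $1/n$.

By Lemma~\ref{lem:dissociated}, all values of $w_G\cdot x$ lie in at most $(4s+1)^{\log_2(1/p)}$ intervals of length $4s$.
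They therefore lie in at most $N_0$ intervals of length $1/n$.
So there are at most $N_0$ wide cells, of total measure at most $N_02^{-K}\le\eta/2$.

Thus $w_G/(2\tau_G+1/n)$ is flat and has norm at most $b$.
Lemma~\ref{lem:flat} gives $\|(I-P_G)w_G\|\le4s(2\tau_G+1/n)$ for every group that is not exceptional.
The lemma follows from \eqref{eq:tau}, since the exceptional groups contain only $\poly(L)$ coordinates.
\end{proof}

\subsection{All coordinates}

One application of Lemma~\ref{lem:local} reduces the number of unknowns by a constant factor.
Applying it to several random partitions leaves only polylogarithmically many.

\begin{lemma}\label{lem:global}
With $\poly(L)/\sqrt p$ queries, one can output at most $e^{\poly(L)}$ subspaces of $\R^n$, each of dimension at most $\poly(L)$, such that with high probability $\dist(w,W)\le\poly(L)$ for one of these subspaces $W$.
\end{lemma}
\begin{proof}
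Let $\kappa=1/(8\log_2n)$, $R=\lceil CL/\kappa^2\rceil$ and $S_0=[n]$.
While $m=|S_t|\ge s$, repeat the following $R$ times independently.
Permute $S_t$ at random and cut it into groups of size $s$, adding any remainder to the last group.
Then apply Lemma~\ref{lem:local} and form the projection $\bigoplus_GP_G$ on $\R^{S_t}$.

Let $M_t$ be the average of the $R$ projections, and set $S_{t+1}=\{i\in S_t:(M_t)_{ii}>1/2\}$.
The trace of $M_t$ is at most $m/4$, so $|S_{t+1}|\le m/2$.
Hence there are at most $\log_2n$ levels, ending with a set $S_*$ of fewer than $s$ coordinates.

Let $O_t$ be the off-diagonal part of $M_t$.
Given the earlier levels, it is an average of $R$ independent symmetric matrices of norm at most one.
The matrix Hoeffding inequality \citep[Theorem 1.3]{tropp} gives
\[
 \Pr[\|O_t-\E O_t\|>\kappa]\le2n\exp(-R\kappa^2/32).
\]
Two given coordinates share a group with probability at most $4s/m$, and the entries of a projection are at most one in magnitude.
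So $\E O_t$ has Frobenius norm at most $4s$, and it has at most $16s^2/\kappa^2$ singular values above $\kappa$.
With high probability, each $O_t$ is therefore within $2\kappa$ in operator norm of a matrix of rank $\poly(L)$.

Define an $n\times n$ matrix $M$ row by row.
For $i\in S_t\setminus S_{t+1}$, take row $i$ of $M_t$, padded with zeros.
For $i\in S_*$, take row $i$ of the identity.
By Lemma~\ref{lem:local}, the vector $(I-M)w$ is small with high probability.

Let $D$ be the diagonal part of $M$ with the entries in $S_*$ replaced by zero, so that $\|D\|\le1/2$.
Deleting rows increases neither rank nor norm.
Summing over levels, we find that $M-D$ is within $2\kappa\log_2n=1/4$ of a matrix $F$ of rank $\poly(L)$.
The learner finds such an $F$ by truncating the singular value decomposition of $M-D$.

The matrix $Z=I-M+F=I-D-(M-D-F)$ is invertible with $\|Z^{-1}\|\le4$, and
\[
 w=Z^{-1}(I-M)w+Z^{-1}Fw .
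\]
Since $(I-M)w$ is small, $w$ is within $\poly(L)$ of
\[
 Z^{-1}\bigl(\operatorname{range}F+\operatorname{span}\{e_i:i\in X\}\bigr)
\]
for some $X\subseteq[n]$ of size at most $\poly(L)$.
Output these subspaces for all such $X$.
If the rank of $F$ exceeds its bound, output the zero subspace instead.
\end{proof}

\subsection{From subspaces to a hypothesis}

Projecting $w$ onto $W$ need not give an accurate halfspace, because the residual can be larger than the unit margin in \eqref{eq:norm}.
The following lemma, proved in Appendix~\ref{app:cover}, shows that a small cover exists nonetheless.

\begin{lemma}\label{lem:cover}
Let $\Lambda\ge L$, and let $W$ be a subspace of dimension at most $\Lambda$.
There is a family of at most $e^{\poly(\Lambda)}$ Boolean functions such that every halfspace whose weight vector $w\in\mathcal W$ satisfies $\dist(w,W)\le\Lambda$ is within error $\poly(\Lambda)\,p$ of a member of the family.
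\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $p=\eps/(C\ln^C(n/\eps))$, so that $L=O(\log(n/\eps))$.
Apply Lemma~\ref{lem:global}, and let $\mathcal H$ be the union of the families that Lemma~\ref{lem:cover} gives for the listed subspaces.
Then $\ln|\mathcal H|\le\poly(L)$.
For $C$ large, with probability at least $9/10$ some $h^*\in\mathcal H$ has $\err(f,h^*)\le\eps/40$.

Give every member of $\mathcal H$ weight one, and run at most $t=\lceil7\ln|\mathcal H|\rceil+200$ rounds.
In each round, let $g$ be the weighted majority of $\mathcal H$.
Use Lemma~\ref{lem:grover}(b) to distinguish $\err(f,g)\le\eps/4$ from $\err(f,g)\ge\eps/2$.
If the test reports the former, stop and output a halfspace nearest to $g$.
Otherwise use Lemma~\ref{lem:grover}(a) to sample a uniform $x$ with $g(x)\ne f(x)$, and halve the weight of every member that errs at $x$.
Give each call error probability $1/(100t)$.

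If the algorithm stops after a correct test, then $\err(f,g)<\eps/2$, so the output has error at most $\eps$.
In any other round with correct calls, the total weight is multiplied by at most $3/4$.
In such a round $\err(f,g)>\eps/4$, so $h^*$ is penalized with conditional probability at most $1/10$.
By Azuma's inequality, it is penalized in at most $t/5$ such rounds, except with probability $e^{-t/50}\le e^{-4}$.
Completing all $t$ rounds would then imply $2^{-t/5}\le|\mathcal H|(3/4)^t$, which is false for our $t$.

The total failure probability is below $1/4$, and the number of queries is $\poly(L)/\sqrt p$.
\end{proof}

\section{Discussion}

Theorems~\ref{thm:lower} and~\ref{thm:main} determine $Q(n,\eps)$ up to a factor polylogarithmic in $n/\eps$.
At small constant error they separate quantum membership queries exponentially from both classical queries and quantum examples.

The upper bound also applies to parameter estimation.
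By Lemma~\ref{lem:mean}, $\err(f,g)\le\eps$ implies $\|\E[(f(x)-g(x))x]\|=O(\eps\sqrt{\log(1/\eps)})$.
So all $n$ Chow parameters $\E[f(x)x_i]$ of a halfspace can be estimated to total Euclidean error $\eps$ with $\poly(\log(n/\eps))/\sqrt\eps$ queries.

We have not optimized the power of the logarithm, which is large.
We also make no claim about running time, since Lemmas~\ref{lem:flat} and~\ref{lem:cover} are implemented by exhaustive search.
The algorithms of \citet{knw} for their settings are gate-efficient.
Whether our query bound can be attained in time $\poly(n,1/\eps)$ remains open.

\appendix

\section{Facts about linear forms}\label{app:facts}

The arguments in this appendix are standard, and we include them in the forms we need.
The first is the level-one inequality.

\begin{lemma}\label{lem:mean}
Let $Z$ be a sum of independent centered variables $Z_i$ with $|Z_i|\le a_i$, and let $M$ be an event of probability $\mu>0$.
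Then $|\E[Z\mid M]|\le\|a\|\sqrt{2\ln(1/\mu)}$.
In particular, $\|\E[x\mid M]\|^2\le2\ln(1/\mu)$ for $x$ uniform on a cube.
\end{lemma}
\begin{proof}
Jensen's inequality and Hoeffding's lemma give $\mu\, e^{\lambda\E[Z\mid M]}\le e^{\lambda^2\|a\|^2/2}$ for all real $\lambda$.
Optimize over $\lambda$.
For the last claim, take $Z=u\cdot x$ with $u=\E[x\mid M]$.
\end{proof}

The next lemma is a version, for biased halfspaces, of the argument of \citet{peres}.

\begin{lemma}\label{lem:blocks}
Let $g(z)=\sign(v\cdot z-t)$ take its rarer label with probability $\mu>0$, and let $T_1,\dots,T_B$ be disjoint sets of variables.
Then $\sum_b\Inf_{T_b}(g)\le\mu\sqrt{8B\ln(1/\mu)}$.
\end{lemma}
\begin{proof}
Assume that the rarer label is $+1$, and let $M=g^{-1}(1)$.
Let $z,\zeta$ be independent and uniform.
Let $z^{(b)}$ be $z$ with the variables in $T_b$ taken from $\zeta$, and let $\xi_b\in\{-1,0,1\}$ be the sign of $v\cdot(z-z^{(b)})$.
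Exchanging $z$ and $\zeta$ on $T_b$ negates $\xi_b$, so
\[
 \Inf_{T_b}(g)=\E[(\one_M(z)-\one_M(z^{(b)}))\xi_b]=2\E[\one_M(z)\xi_b].
\]
The $\xi_b$ are independent and centered.
Apply Lemma~\ref{lem:mean} to their sum.
\end{proof}

Geometrically decreasing weights give strong anticoncentration, as used by \citet{servedio}.

\begin{lemma}\label{lem:lacunary}
Let $J$ be even.
If at least $J$ nonempty classes lie above the class of $j$, or if $v_j=0$, then flipping $z_j$ changes $\sign(v\cdot z-t)$ with probability at most $2^{-J/2}$.
\end{lemma}
\begin{proof}
Assume $v_j\ne0$ and put $q=J/2$.
From alternate classes, choose weights of magnitudes $a_1,\dots,a_q$ with $a_i>2a_{i+1}$ and $a_q\ge|v_j|$.
Their $2^q$ signed sums are pairwise at least $2a_q$ apart.
Given the other variables, $j$ is pivotal only if this sum lies in a fixed open interval of length $2|v_j|$.
At most one sum does.
\end{proof}

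The following is the dissociated-set argument of \citet{tv}, with a tolerance.

\begin{lemma}\label{lem:dissociated}
For every $w\in\mathcal W$, there are $q\le\log_2(1/p)$ vectors $a^1,\dots,a^q\in\{-1,0,1\}^n$ and reals $\alpha_1,\dots,\alpha_q$ with $\|w-\sum_j\alpha_ja^j\|_\infty\le1$.
\end{lemma}
\begin{proof}
Let $R\subseteq[n]$ be maximal such that $|c\cdot w_R|>1$ for all nonzero $c\in\{-1,0,1\}^R$.
The $2^{|R|}$ signed sums of $w_R$ are more than $2$ apart, so \eqref{eq:norm} gives $p\le2^{-|R|}$.
By maximality, every $w_i$ is within one of a $\{-1,0,1\}$-combination of the entries of $w_R$.
Take these entries as the $\alpha_j$.
\end{proof}

Finally we recall barycentric spanners.

\begin{lemma}[\citealp{ak}]\label{lem:spanner}
A compact set spanning a $d$-dimensional space contains $d$ vectors such that each of its elements is a combination of them with coefficients in $[-1,1]$.
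\end{lemma}
\begin{proof}
Choose $d$ vectors that maximize the absolute determinant, and apply Cramer's rule.
\end{proof}

\section{Proof of Lemma~\ref{lem:flat}}\label{app:flat}

\begin{proof}
The flat vectors of norm at most $b$ form a compact set, since there are finitely many choices of $\Omega$.
Choose at most $2s$ of them as in Lemma~\ref{lem:spanner}, and let $\Omega_*$ be the intersection of their sets $\Omega$.
Its measure $m$ is at least $1-2s\eta=49/50$.
Every flat $u$ with $\|u\|\le b$ satisfies $|u\cdot(x-y)|\le2s$ whenever $x,y\in\Omega_*$ share a cell.

Let $x$ be uniform on $\Omega_*$, and let $\mu$ be its conditional mean given its cell.
Put
\[
 \Sigma=\E[(x-\mu)(x-\mu)^{\mathsf T}]=\E[xx^{\mathsf T}]-\E[\mu\mu^{\mathsf T}].
\]
A linear form of unit norm has fourth moment at most $3$ on the whole cube.
Cauchy--Schwarz therefore gives $\E[xx^{\mathsf T}]\succeq(1-\sqrt{3/50})I\succeq\frac34I$.
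Let $m_Z$ be the measure of $Z\cap\Omega_*$ for a cell $Z$.
By Lemma~\ref{lem:mean} and concavity of the logarithm,
\[
 \E\|\mu\|^2\le\sum_{Z:\,m_Z>0}\frac{m_Z}m\,2\ln\frac1{m_Z}\le2\ln\frac{2^K}m\le2(K+1).
\]

Let $W_G$ be the span of the eigenvectors of $\Sigma$ with eigenvalue below $1/4$.
On unit vectors of $W_G$, the quadratic form $\E[\mu\mu^{\mathsf T}]$ is at least $1/2$.
The trace bound above thus gives $\dim W_G\le4(K+1)$.
For flat $u$ with $\|u\|\le b$, we have $\dist(u,W_G)^2\le4u^{\mathsf T}\Sigma u\le16s^2$.
\end{proof}

\section{Proof of Lemma~\ref{lem:cover}}\label{app:cover}

\begin{proof}
Let $\mathcal W'=\{w\in\mathcal W:\dist(w,W)\le\Lambda\}$, which we may assume is nonempty.

\emph{An integer description.}
Apply Lemma~\ref{lem:spanner} to the projection of $\mathcal W'$ onto $W$.
This gives $w^1,\dots,w^d\in\mathcal W'$, with $d\le\Lambda$, such that every $w\in\mathcal W'$ is within $(d+1)\Lambda$ of some $\sum_kc_kw^k$ with $|c_k|\le1$.
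Apply Lemma~\ref{lem:dissociated} to each $w^k$, and round the entries of the remainder to multiples of $1/n$.
This puts $w^k$ within Euclidean distance one of the span of at most $\log_2(1/p)+1$ integer vectors with entries in $[-n,n]$.

Let $U$ be the matrix whose rows are all these vectors.
It has $\poly(\Lambda)$ rows and does not depend on the target.
Every $w\in\mathcal W'$ can be written as
\[
 w=U^{\mathsf T}\alpha+r,\qquad\|r\|\le3\Lambda^2 .
\]
Fix such a $w$, with threshold $\theta$ and halfspace $f$.

\emph{A statistic that nearly determines $f$.}
Let $\lambda=(8\ln(2/p))^{-1/2}$.
Cut $[n]$ greedily into consecutive intervals $I$, each of which is a singleton or has $\|r_I\|\le\lambda$.
On the union of any two consecutive intervals, $r$ has norm greater than $\lambda$.
So the number $B$ of intervals is at most $\poly(\Lambda)$.

Let $U_I$ consist of the columns of $U$ in $I$.
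Let $\Phi(x)$ record $x_I$ for each singleton interval and $U_Ix_I$ for each other interval.
Then $\Phi$ has at most $e^H$ fibers, where $H=\poly(\Lambda)$.

Let $x$ be uniform, and let $y$ be uniform on the fiber of $x$.
Fibers are products over the intervals.
So if we pass from $x$ to $y$ one interval at a time, every intermediate point is uniform.
A singleton step changes nothing.
Any other step changes the linear form by $r_I\cdot(y_I-x_I)$.
By Hoeffding's inequality, applied to $x_I$ and $y_I$ separately, this has magnitude below one except with probability $2p$.
Such a step changes the label only if it starts at a point $x'$ with $|w\cdot x'-\theta|<1$, which has probability below $p$ by \eqref{eq:norm}.
Hence $\Pr[f(x)\ne f(y)]\le3Bp$, and the event
\[
 E=\{f(x)(w\cdot y-\theta)<1\}
\]
has probability at most $(3B+1)p$.

\emph{Averaging over fibers.}
We have $f(x)(w\cdot x-\theta)>0$ and $w\cdot(y-x)=r\cdot(y-x)$.
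Therefore
\[
 \bigl[1-f(x)(w\cdot y-\theta)\bigr]_+\le\one_E\,(1+|r\cdot x|+|r\cdot y|).
\]
For $a=\|r\|\sqrt{2\ln(1/p)}$, integrating Hoeffding's tail bound gives $\E[|r\cdot x|-a]_+\le2\|r\|p$, and likewise for $y$.
So the right side has expectation at most $(1+2a)\Pr[E]+4\|r\|p\le\poly(\Lambda)p$.

Let $\mu(x)=\E[y\mid x]$ be the mean of the fiber of $x$.
By Jensen's and Markov's inequalities,
\begin{equation}\label{eq:margin}
 f(x)(w\cdot\mu(x)-\theta)>\tfrac12
 \qquad\text{except with probability }\poly(\Lambda)\,p .
\end{equation}
Call a fiber \emph{heavy} if its measure is at least $pe^{-H}$.
The other fibers have total measure at most $p$.
By Lemma~\ref{lem:mean}, the mean $\mu$ of a heavy fiber satisfies $\|\mu\|^2\le2(H+L)$.

\emph{Reducing the residual.}
Start with the subspace $V=\{0\}$, and write $P_V$ for the projection onto it.
While the mean $\mu$ of some heavy fiber has $|(r-P_Vr)\cdot\mu|>1/2$, enlarge $V$ to contain $\mu$.
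Each step decreases $\|r-P_Vr\|^2$ by at least $1/(8(H+L))$, so there are at most $\poly(\Lambda)$ steps.
Put $w'=U^{\mathsf T}\alpha+P_Vr$.
By \eqref{eq:margin}, the function
\begin{equation}\label{eq:hyp}
 x\mapsto\sign(w'\cdot\mu(x)-\theta),
\end{equation}
with zero assigned the label $-1$, is within error $\poly(\Lambda)p$ of $f$.

\emph{Counting.}
There are at most $e^{\poly(\Lambda)}$ choices of intervals, and these determine $\Phi$ and $\mu$.
The subspace $V$ is spanned by $\poly(\Lambda)$ of the at most $e^H$ fiber means, so it has at most $e^{\poly(\Lambda)}$ choices.
Given these, $(w',\theta)$ ranges over a space of dimension $\poly(\Lambda)$, and \eqref{eq:hyp} is determined by the signs of at most $e^H$ linear forms on that space.
By Sauer's lemma there are at most $e^{\poly(\Lambda)}$ such sign patterns.
The functions \eqref{eq:hyp} form the required family.
\end{proof}

\end{document}
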